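\documentclass[12pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{parskip}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\df}[1]{\textbf{\textit{#1}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\sphere}{\mathbf{S}}
\newcommand{\disk}{\mathbf{D}}
\newcommand{\proj}{\mathbf{P}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\DeclareMathOperator{\orth}{O}
\DeclareMathOperator{\sorth}{SO}
\DeclareMathOperator{\isom}{Isom}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}

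\begin{document}

\begin{center}
{\Large
Strong equivariant deformation retractions \\
from the homeomorphism groups of the 2-sphere and the 3-sphere \\
to the orthogonal groups \par
}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{abstract}
We prove that the homeomorphism group of the 2-sphere has a strong deformation retraction to $\orth_3$ that commutes with all isometries on both sides.
This answers a question of Dobbins, whose retraction allows only the antipodal map on the right.
We also prove that the homeomorphism group of the 3-sphere has a strong deformation retraction to $\orth_4$ that commutes with $\orth_4$ on the left and, on the right, with any given finite group of isometries that acts freely.
For spheres of higher dimension no deformation retraction exists.
The main step for the 3-sphere is to show that the homeomorphism group of every compact 3-manifold is an absolute neighborhood retract, which settles the homeomorphism group problem in dimension 3.
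\end{abstract}

\section{Introduction}

Write $\sphere^n$ for the unit sphere in $\R^{n+1}$ and $\proj^n$ for its quotient by $\Z_2=\{1,-1\}$.
For a compact manifold $M$, write $\hom(M)$ for the group of homeomorphisms of $M$ with the topology of uniform convergence.
When $M$ is Riemannian, a pair of isometries $(Q,R)$ acts on $\hom(M)$ by
\[ (Q,R)f=Q\circ f\circ R^{-1}, \]
and this action preserves the isometry group $\isom(M)$.
We prove the following.

\begin{theorem}\label{theoremTwo}
The group $\hom(\sphere^2)$ has a strong $(\orth_3\times\orth_3)$-equivariant deformation retraction to $\orth_3$.
\end{theorem}

\begin{corollary}\label{corollaryTwo}
The group $\hom(\proj^2)$ has a strong $(\sorth_3\times\sorth_3)$-equivariant deformation retraction to $\sorth_3$.
\end{corollary}

\begin{theorem}\label{theoremThree}
Let $\Gamma$ be a finite subgroup of $\orth_4$ that acts freely on $\sphere^3$, for example $\Z_2$.
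Then $\hom(\sphere^3)$ has a strong $(\orth_4\times\Gamma)$-equivariant deformation retraction to $\orth_4$.
\end{theorem}

\begin{corollary}\label{corollaryThree}
Let $M$ be a closed orientable 3-manifold of constant curvature $1$ or $-1$, for example $\proj^3$.
Then $\hom(M)$ has a strong deformation retraction to $\isom(M)$ that is equivariant for the left action of $\isom(M)$.
\end{corollary}

The first deformation retraction of $\hom(\sphere^2)$ to $\orth_3$ is due to Hellmuth Kneser \cite{kneser}; see also \cite{friberg}.
Michael Gene Dobbins made it equivariant on one side and asked whether it can be made equivariant on both \cite{dobbinsGrassmannians}.
He then used curvature flow to obtain equivariance for $\orth_3\times\Z_2$ \cite{dobbinsProjective}, which proved Mary-Elizabeth Hamstrom's conjecture that $\hom(\proj^2)$ deformation retracts to $\sorth_3$ \cite{hamstrom}.
Theorem \ref{theoremTwo} answers his question, and the case $\Gamma=\Z_2$ of Theorem \ref{theoremThree} is his theorem one dimension higher.
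In dimension 3, the inclusions in Theorem \ref{theoremThree} and Corollary \ref{corollaryThree} are weak homotopy equivalences by work of Cerf, Hatcher, Gabai, and Bamler and Kleiner \cite{cerf,hatcherSmale,gabai,bamlerkleiner}.
As far as we know, no deformation retraction of $\hom(\sphere^3)$ to $\orth_4$ was known, even without equivariance.
The missing ingredient is the following.

\begin{theorem}\label{theoremANR}
For every compact 3-manifold $M$, the group $\hom(M)$ is an absolute neighborhood retract (ANR), and hence a manifold modeled on $\ell_2$.
The group of homeomorphisms of the 3-ball that fix the boundary pointwise is an absolute retract (AR).
\end{theorem}

\subsection{Motivation from infinite-dimensional topology}

A weak homotopy equivalence only lets us deform families with a finite-dimensional parameter.
To deform the whole group at once, we need to know that it has the homotopy type of a CW complex, as every ANR does.
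The homeomorphism group problem asks whether $\hom(M)$ is an ANR for every compact manifold $M$; see \cite{west}.
These groups are locally contractible by theorems of \v{C}ernavski\u{\i} and of Edwards and Kirby \cite{cernavskii,edwardskirby}, but this does not suffice for a space of infinite dimension.
The answer is yes for surfaces, by Mason and by Luke and Mason \cite{mason,lukemason}.
It is also yes for groups of piecewise linear homeomorphisms \cite{haver} and for Hilbert cube manifolds \cite{ferry}.
To our knowledge the problem was open in every finite dimension greater than 2.

\subsection{Scope of the results}

The symmetry group in Theorem \ref{theoremTwo} cannot be enlarged.
If $a$ and $b$ are homeomorphisms with $a\orth_3b^{-1}=\orth_3$, then both normalize $\orth_3$, so both belong to $\orth_3$ by Lemma \ref{lemmaInfinite}.
The range of dimensions cannot be enlarged either.
The quotient $\hom(\sphere^n)/\orth_{n+1}$ has the weak homotopy type of $\mathrm{Top}(n)/\orth(n)$, whose third homotopy group is nontrivial for $n\geq4$; see \cite[Essay V]{kirbysiebenmann} and \cite[\S 8.7]{freedmanquinn}.
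Since $n\leq 1$ is elementary, the statement of \cite[Theorem 1.1]{dobbinsProjective} holds for $\sphere^n$ exactly when $n\leq3$.

We do not prove equivariance under all of $\orth_4\times\orth_4$ for the 3-sphere.
That would imply a version of the Smale conjecture for every spherical 3-orbifold.
We also do not treat the subgroups preserving null sets that are studied in \cite{dobbinsProjective}.
Our retractions come from extension theorems and are not given by formulas.

\subsection{Organization}

Section \ref{sectionRetracts} reduces both main theorems to a statement about a neighborhood of the identity and a comparison of fixed sets.

Section \ref{sectionTwo} treats the 2-sphere.
We find charts in which the squared distance between two points is a convex function of the pair.
In such a chart, replacing part of a homeomorphism by a harmonic map cannot increase its distance from the identity.
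Harmonic replacement was used to smooth planar homeomorphisms by Iwaniec, Kovalev, and Onninen \cite{iko}, and our iteration resembles the Schwarz alternating method.

Section \ref{sectionThree} treats dimension 3.
The new step is to select a smooth surface near the image of a standard surface, continuously in the homeomorphism.
This works for a parameter space of infinite dimension because Hatcher and Ivanov's theorem on incompressible surfaces applies to any irreducible region, however complicated.
The rest is handle straightening, using Kirby's torus trick \cite{kirby} and Edwards' wrapping \cite{edwardskirby}.
Hamilton straightened a single 3-dimensional handle by a torus trick \cite{hamilton}, and Pardon used incompressible surfaces to smooth finite group actions \cite{pardon}.

\subsection{Definitions and Notation}

Let $\disk^k$ be the closed unit ball in $\R^k$.
We write composition as a product.
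For a homeomorphism $f$, let $\|f\|=\sup_x\dist(f(x),x)$, where on $\sphere^2$ we use the distance of $\R^3$.
Then $\|fg\|\leq\|f\|+\|g\|$ and $\|f^{-1}\|=\|f\|$, and conjugation by an isometry preserves $\|f\|$.
Let $\B_r=\{f\in\hom(M):\|f\|<r\}$.
Subgroups of Lie groups are always closed, and $X^H$ is the set of points of $X$ fixed by $H$.
A single group of isometries acts on $\hom(M)$ by conjugation, so $\B_r^H$ consists of the maps in $\B_r$ that commute with $H$.
For $H,H'\leq\isom(M)$, let $\N(H,H')=\{f\in\hom(M):fHf^{-1}=H'\}$.

\section{Equivariant retracts}\label{sectionRetracts}

Here $G$ is a compact Lie group and all $G$-spaces are metrizable.
A $G$-space $X$ is a \df{$G$-ANR} when every equivariant map to $X$ from a closed invariant subset of a $G$-space $Z$ extends equivariantly to an invariant neighborhood of that subset.
It is a \df{$G$-AR} when the extension can always be defined on all of $Z$.
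We use the following standard facts \cite{murayama,jamessegal}.

\begin{enumerate}[label=(R\arabic*)]
\item\label{Rbasic}
Invariant open subsets, equivariant retracts, and finite products of $G$-ANRs are $G$-ANRs, and so is a $G$-space covered by invariant open $G$-ANRs.
Orbits $G/H$ are $G$-ANRs.
A $G$-ANR is an $H$-ANR for every $H\leq G$.
Convex subsets of Fr\'echet spaces are ARs.
\item\label{Rjs}
(James--Segal.)
An equivariant map of $G$-ANRs that is a weak homotopy equivalence on $H$-fixed sets for every $H\leq G$ is a $G$-homotopy equivalence.
If it is the inclusion of a closed subspace, then it is also a $G$-cofibration, so the subspace is a strong equivariant deformation retract.
A $G$-ANR whose fixed sets are all contractible is a $G$-AR.
\end{enumerate}

\subsection{Reduction to the identity}

Let $M$ be a closed Riemannian manifold.
The first lemma below is known (compare \cite{antonyan}), and we include its short proof.

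\begin{lemma}\label{lemmaLocal}
If every point $x$ of a $G$-space $X$ has an open neighborhood that is a $G_x$-ANR for the stabilizer $G_x$, then $X$ is a $G$-ANR.
\end{lemma}

\begin{lemma}\label{lemmaReduction}
Let $\Gamma\leq\isom(M)$, and suppose that $\B_r$ is a $\Gamma$-ANR for some $r>0$.
\begin{enumerate}
\item
The group $\hom(M)$ is a $\Gamma$-ANR and an $(\isom(M)\times\Gamma)$-ANR.
\item
Suppose also that $\isom(M)^L\to\hom(M)^L$ is a weak homotopy equivalence for every $L\leq\isom(M)\times\Gamma$.
Then $\hom(M)$ has a strong $(\isom(M)\times\Gamma)$-equivariant deformation retraction to $\isom(M)$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemmaLocal}]
Let $H=G_x$ and let $S$ be a slice at $x$.
Exponentiating an $H$-invariant complement of the Lie algebra of $H$ gives a local section $s:O\to G$ of $G\to G/H$ with $s(hy)=hs(y)h^{-1}$ for $h\in H$.
The map $(y,p)\mapsto s(y)p$ is an $H$-equivariant open embedding of $O\times S$ in $X$.
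After shrinking $O$ and $S$, its image lies in the given neighborhood, so its retract $S$ is an $H$-ANR.

To extend an equivariant map $\phi:A\to GS\cong G\times_HS$, first extend the composite $A\to G/H$ to an invariant neighborhood.
This neighborhood has the form $G\times_HT$, where $T$ is the preimage of the coset $H$.
Now extend the $H$-map $A\cap T\to S$ to a neighborhood in $T$, and translate by $G$.
So the open sets $GS$ are $G$-ANRs, and \ref{Rbasic} applies.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemmaReduction}]
For either action, a subgroup that fixes $f$ has the form
\begin{equation}\label{equationGraph}
L=\{(fRf^{-1},R):R\in H\},\qquad H\leq\Gamma.
\end{equation}
The map $g\mapsto fg$ carries $\B_r$ with the action of $H$ to a neighborhood of $f$ with the action of $L$.
So part 1 follows from Lemma \ref{lemmaLocal}.
Since $\isom(M)$ is a single orbit, part 2 follows from \ref{Rjs}.
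\end{proof}

If $H$ in \eqref{equationGraph} is finite and $H'=fHf^{-1}$, then $\hom(M)^L$ is open and closed in $\N(H,H')$.
Indeed, the isomorphism $H\to H'$ induced by an element of $\N(H,H')$ is locally constant.

\subsection{Contractible balls}

The next lemma lets us handle one subgroup at a time.
It needs each ball to be contractible within itself, and not only within a larger ball.

\begin{lemma}\label{lemmaBalls}
Let $G\leq\isom(M)$ and $r_0>0$.
If $\B_r^H$ is a contractible ANR for all $H\leq G$ and $0<r\leq r_0$, then $\B_r$ is a $G$-AR for all $0<r\leq r_0$.
\end{lemma}

\begin{proof}
Compact Lie groups satisfy the descending chain condition, so we may assume that the conclusion holds for every proper subgroup of $G$.

We first claim that if $T$ is a $G$-space with $T^G=\emptyset$ and $r\leq r_0$, then every equivariant map to $\B_r$ from a closed invariant subset of $T$ extends to $T$.
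By the slice theorem, $T$ has a locally finite cover by closed invariant sets of the form $G\times_HS$ with $H\neq G$.
Equivariant maps on such a set correspond to $H$-maps on $S$, and $\B_r$ is an $H$-AR.
So we can well-order the cover and extend over one set at a time.

Now put $r=r_0/3$, and consider an equivariant map $\phi:A\to\B_r$ on a closed invariant subset of a $G$-space $Z$.
Since $\B_r^G$ is an AR, the restriction of $\phi$ to $A^G$ extends over $Z/G$.
This gives an invariant map $\rho:Z\to\B_r^G$.
Define an equivariant map $\phi':A\cup Z^G\to\B_{2r}$ by $\phi'(z)=\phi(z)\rho(z)^{-1}$ on $A$ and $\phi'(z)=\id$ on $Z^G$.
Extend $\|\phi'\|$ to an invariant continuous function $Z\to[0,2r]$, and add $\min(r,\dist(z,Z^G))$ for an invariant metric.
We obtain an invariant function $\delta:Z\to[0,r_0]$ that vanishes exactly on $Z^G$ and exceeds $\|\phi'\|$ on $A\setminus Z^G$.

Let $r_n=2^{-n}r_0$.
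By the claim, we can extend $\phi'$ over each set $\{\delta=r_n\}$ with values in $\B_{r_n}$, and then over each set $\{r_{n+1}\leq\delta\leq r_n\}$ with values in $\B_{r_n}$.
The resulting equivariant map $\Phi$ is continuous off $Z^G$ by local finiteness, and it is continuous at $Z^G$ because $\|\Phi\|\leq2\delta$.
The map $z\mapsto\Phi(z)\rho(z)$ extends $\phi$ and takes an invariant neighborhood of $A$ into $\B_r$.
Hence $\B_{r_0/3}$ is a $G$-ANR.
By Lemma \ref{lemmaReduction} every ball is a $G$-ANR, and \ref{Rjs} finishes the proof.
\end{proof}

\section{The 2-sphere}\label{sectionTwo}

In this section $M=\sphere^2$, and we check the hypotheses of Lemmas \ref{lemmaBalls} and \ref{lemmaReduction}.
The first two subsections contract $\B_r^H$ for finite $H$.
The third supplies the remaining facts about finite groups, and the fourth deals with infinite groups.

\subsection{Charting}

For $p\in\sphere^2$ and $x$ in the tangent plane at $p$, let
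\[ \kappa_p(x)=\exp_p\big((1+|x|^2)x\big). \]
The cubic term is there to outweigh the positive curvature of the sphere.

\begin{lemma}\label{lemmaConvex}
There are $a,\eta>0$ such that $\kappa_p$ embeds the disk $\{|x|\leq a\}$ and the following holds.
For every $p$ and every smooth $w:\sphere^2\to\R$ with $\|w\|_{C^2}\leq\eta$, the function
\[ \Psi_w(x,y)=e^{w(\kappa_p(y))}\,|\kappa_p(x)-\kappa_p(y)|^2 \]
is convex on $\{|x|\leq a,\ |y|\leq a\}$.
\end{lemma}

\begin{proof}
By symmetry we may fix $p$.
Put $v=x-y$ and $A(y,v)=\int_0^1D\kappa_p(y+tv)\,dt$.
Then $\Psi_w=q_w[v,v]$, where $q_w(y,v)=e^{w(\kappa_p(y))}A^{\mathsf T}A$ is a symmetric bilinear form depending smoothly on $(y,v)$.
The form $q_0$ is an even function of $(y,v)$.
Also, $q_0(y,0)$ is the pullback of the round metric, with radial eigenvalue $1+6|y|^2+O(|y|^4)$ and tangential eigenvalue $1+\frac53|y|^2+O(|y|^4)$.

Let primes denote derivatives along a line with direction $(\dot y,\dot v)$.
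At the origin we have $q_0=I$, $q_0'=0$, and $q_0''\geq(3|\dot y|^2-C|\dot v|^2)I$ for some constant $C>0$.
So if $a$ and $\eta$ are small, then throughout the domain
\[ q_w\geq\tfrac12I,\qquad \|q_w'\|\leq\tfrac1{10}(|\dot y|+|\dot v|),\qquad q_w''\geq\big(2|\dot y|^2-(C+1)|\dot v|^2\big)I. \]
Since $|v|\leq 2a$, we may also assume $\frac25|v|+(C+1)|v|^2\leq\frac12$.
Then
\[ \Psi_w''=2q_w[\dot v,\dot v]+4q_w'[v,\dot v]+q_w''[v,v]
\geq\tfrac12|\dot v|^2-\tfrac25|\dot v||\dot y||v|+2|\dot y|^2|v|^2\geq0.\qedhere \]
\end{proof}

\subsection{Relaxing}

A \df{small disk} is a set $D=\kappa_p(\{|x|\leq\rho\})$ with $0\leq\rho\leq a/2$.
Fix $r_0\in(0,1)$ such that the $r_0$-neighborhood of each small disk lies in $\kappa_p(\{|x|<a\})$.
Let $f\in\B_{r_0}$, and let $E$ be a finite union of disjoint small disks.
For each disk $D$ of $E$, use the chart $\kappa_p$ in both the domain and the range, and replace $f$ on $f^{-1}(D)$ by the Euclidean harmonic map with the same boundary values.
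Call the result $R_Ef$.

The Rad\'o--Kneser--Choquet theorem says that the harmonic extension of a homeomorphism from the boundary of a Jordan domain onto a convex curve is a homeomorphism onto the enclosed region \cite[Chapter 3]{duren}.
So $R_Ef\in\hom(\sphere^2)$.
The construction is natural under isometries, so if $H$ preserves $E$ and commutes with $f$, then $H$ commutes with $R_Ef$.
For a smooth function $w$ on the sphere, let
\[ N_w(f)=\max_x\,e^{w(f(x))}|f(x)-x|^2. \]

\begin{lemma}\label{lemmaRelax}
The operation $R_E$ satisfies the following.
\begin{enumerate}
\item
The map $R_Ef$ depends continuously on $f$ and the radii of the disks, and it equals $f$ when the radii are $0$.
\item
If $\|w'\|_{C^2}\leq\eta$ and $w'\leq w$ outside $\inte E$, then $N_{w'}(R_Ef)\leq N_w(f)$.
In particular, $\|R_Ef\|\leq\|f\|$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lemmaContract}
If $H\leq\orth_3$ is finite and $0<r\leq r_0$, then $\B_r^H$ is contractible.
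\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemmaRelax}]
For part 1 it is enough to consider one disk, and we work in its chart.
The distance from $R_Df$ to $f$ is at most the diameter of $D$, which gives continuity at radius 0.
Suppose that $f_n\to f$ and that the radii of $D_n$ converge to the positive radius of $D$.
The regions $\Omega_n=f_n^{-1}(D_n)$ have uniformly convergent boundary parameterizations.
By Rad\'o's theorem \cite[Theorem 2.11]{pommerenke}, their normalized Riemann maps $\psi_n:\disk^2\to\Omega_n$ converge uniformly to the Riemann map $\psi$ of $\Omega=f^{-1}(D)$.
The harmonic maps $(R_{D_n}f_n)\psi_n$ have boundary values $f_n\psi_n$, so they converge uniformly to $(R_Df)\psi$.
The maps $(R_Df)\psi_n$ have the same uniform limit.
Hence $R_{D_n}f_n-R_Df\to0$ uniformly on $\Omega_n$.
The same holds off $\Omega_n$, because there $R_{D_n}f_n=f_n$, and $R_Df=f$ off $\inte\Omega$, and $\Omega\setminus\Omega_n$ lies in a shrinking neighborhood of $\partial\Omega$.

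For part 2, the map $x\mapsto(x,R_Ef(x))$ is harmonic on the interior of each $f^{-1}(D)$.
By Lemma \ref{lemmaConvex}, its composite with $\Psi_{w'}$ is subharmonic, so it attains its maximum on the boundary.
Thus the maximum defining $N_{w'}(R_Ef)$ is attained at a point $x$ with $R_Ef(x)=f(x)\notin\inte E$, and there $w'(f(x))\leq w(f(x))$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemmaContract}]
Every point is the center of a small disk of positive radius whose $H$-translates are pairwise equal or disjoint.
So there are $H$-invariant unions $E_1,\dots,E_m$ of disjoint small disks whose interiors cover the sphere.
Choose smooth functions $b_j\geq0$, positive exactly on $\inte E_j$, and so small that all the sums $w_j=b_1+\dots+b_j$ have $C^2$-norm at most $\eta$.
Let $R=R_{E_m}\cdots R_{E_1}$.
Applying Lemma \ref{lemmaRelax} to the consecutive weights $0,w_1,\dots,w_m$ gives $N_{w_m}(Rf)\leq N_0(f)$.
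Hence
\[ \|Rf\|\leq c\|f\|,\qquad\text{where } c=e^{-\min w_m/2}<1. \]
Growing the disks from their centers, for one $E_j$ after another, gives a homotopy from the identity of $\B_r^H$ to $R$ that never increases the norm.
Use it to pass from $R^nf$ to $R^{n+1}f$ during the time interval $[1-2^{-n},1-2^{-n-1}]$.
On that interval the norm is at most $c^nr$, so the homotopy extends continuously to time 1 with constant value $\id$.
\end{proof}

\subsection{Descending}

For finite $H\leq\orth_3$, the quotient $\sphere^2/H$ is a compact surface with finitely many cone points and corners, each marked by its order.
The remaining facts about finite groups are classical facts about these surfaces.

\begin{lemma}\label{lemmaFinite}
For finite $H\leq\orth_3$, the group $\hom(\sphere^2)^H$ is an ANR.
For finite $L\leq\orth_3\times\orth_3$, the inclusion $\orth_3^L\to\hom(\sphere^2)^L$ is a weak homotopy equivalence.
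\end{lemma}

\begin{proof}
By covering space theory, $\N(H,H')$ is a finite covering space of the space of homeomorphisms $\sphere^2/H\to\sphere^2/H'$ that respect the markings.
The preimage of the isometries is $\N(H,H')\cap\orth_3$.

In particular, $\hom(\sphere^2)^H$ is locally homeomorphic to the group of homeomorphisms of $\Sigma=\sphere^2/H$ that fix the marked points.
Evaluation at these points is a locally trivial fibration of $\hom(\Sigma)$ with this group as fiber.
Since $\hom(\Sigma)$ is an ANR \cite{lukemason}, so is the fiber.

For the second statement, we may assume that $L$ has the form \eqref{equationGraph}, and it is enough to compare isometries with homeomorphisms of the quotients.
By the classification of finite subgroups of $\orth_3$, the marked surface determines $H$ up to conjugacy in $\orth_3$, so we may take $H'=H$.
The possible quotients and their isometry groups are as follows, where $\Pi$ is the group of permutations of the marked points that preserve their orders.
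\begin{center}
\begin{tabular}{ll}
quotient & isometry group\\ \hline
sphere with 0, 2, or 3 cone points & $\orth_3$, \ $\orth_2\times\Z_2$, \ $\Pi\times\Z_2$\\
projective plane with 0 or 1 cone points & $\sorth_3$, \ $\orth_2$\\
disk with no corners and at most 1 cone point & $\orth_2$\\
disk with 2 or 3 corners & $\Z_2\times\Z_2$, \ $\Pi$\\
disk with 1 corner and 1 cone point & $\Z_2$
\end{tabular}
\end{center}
In each case the inclusion into the group of marked homeomorphisms is a weak homotopy equivalence.
For the unmarked sphere and projective plane this is \cite{kneser,hamstrom}, and their marked cases follow from the evaluation fibration.
For the disks, restrict to the boundary circle and apply Alexander's trick, centered at the cone point if there is one.
\end{proof}

\subsection{Untwisting}

An infinite subgroup of $\orth_3$ either contains $\sorth_3$ or is conjugate to a group between the group $\sorth_2$ of rotations about the polar axis and its normalizer $\mathrm{A}=\orth_2\times\Z_2$.

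\begin{lemma}\label{lemmaInfinite}
The following hold.
\begin{enumerate}
\item
In $\hom(\sphere^2)$, the centralizer of $\sorth_3$ is $\Z_2$ and its normalizer is $\orth_3$.
\item
The group $\N(\sorth_2,\sorth_2)$ has a strong $(\mathrm{A}\times\mathrm{A})$-equivariant deformation retraction to $\mathrm{A}$.
\item
If $\sorth_2\leq H\leq\mathrm{A}$ and $0<r\leq r_0$, then $\B_r^H$ is a contractible ANR.
\end{enumerate}
\end{lemma}

\begin{proof}
A homeomorphism that commutes with $\sorth_3$ sends each point $p$ to a point with the same stabilizer, that is, to $\pm p$.
Every automorphism of $\sorth_3$ is inner, so part 1 holds.

Use longitude $\theta$ and colatitude $s\in[0,\pi]$.
The normalizer of $\sorth_2$ consists of the maps
\[ f(\theta,s)=(\pm\theta+\alpha(s),\,\beta(s)), \]
where $\beta$ is a homeomorphism of $[0,\pi]$ and $\alpha:(0,\pi)\to\R$ is continuous and determined up to adding a multiple of $2\pi$.
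Its topology is that of uniform convergence of $\beta$ and locally uniform convergence of $\alpha$.
Move $\alpha$ linearly to the constant $\alpha(\pi/2)$, and move $\beta$ linearly to the isometry of $[0,\pi]$ with the same orientation.
This commutes with both actions of $\mathrm{A}$ and proves part 2.

For $f\in\B_r^H$, the sign is $+$, the map $\beta$ is increasing, and we can normalize $\alpha$ by $|\alpha(\pi/2)|<\pi$.
Commuting with $H$ then imposes only conditions of the form $\alpha=0$, or $\alpha(\pi-s)=\pm\alpha(s)$, or $\beta(\pi-s)=\pi-\beta(s)$.
So $\B_r^H$ is an open subset of a convex set in a Fr\'echet space, and it is an ANR.

To contract it, first scale $\alpha$ to 0 and then move $\beta$ linearly to the identity.
The second stage does not increase displacement, and neither does the first stage at colatitudes where $|\alpha(s)|\leq\pi$.
Suppose $|\alpha(s)|>\pi$, say with $s<\pi/2$.
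Then $|\alpha(s')|=\pi$ for some $s'\in(s,\pi/2)$.
Points of colatitude $s'$ move a spherical distance $\min(s'+\beta(s'),\,2\pi-s'-\beta(s'))$, which is less than $\pi/3$ and so equals $s'+\beta(s')$.
Whatever the longitudes, points of colatitude $s$ move at most $s+\beta(s)<s'+\beta(s')$.
So the contraction stays in $\B_r^H$.
\end{proof}

\subsection{Putting it together}

\begin{proof}[Proof of Theorem \ref{theoremTwo} and Corollary \ref{corollaryTwo}]
By Lemmas \ref{lemmaContract}, \ref{lemmaFinite}, and \ref{lemmaInfinite}, the set $\B_r^H$ is a contractible ANR for all $H\leq\orth_3$ and $r\leq r_0$.
By Lemma \ref{lemmaBalls}, $\B_{r_0}$ is an $\orth_3$-AR.
To apply Lemma \ref{lemmaReduction}, it remains to compare the fixed sets of a group $L$ of the form \eqref{equationGraph}.
If $L$ is finite, use Lemma \ref{lemmaFinite}.
If $\dim L=3$, the two fixed sets are equal by Lemma \ref{lemmaInfinite} part 1.
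If $\dim L=1$, conjugate $L$ so that both of its projections have identity component $\sorth_2$.
Then $L\leq\mathrm{A}\times\mathrm{A}$ and $\hom(\sphere^2)^L\subset\N(\sorth_2,\sorth_2)$, so part 2 of that lemma deforms one fixed set to the other.

Lifting identifies $\hom(\proj^2)$ with the orientation preserving homeomorphisms of $\sphere^2$ that are fixed by $(-1,-1)$.
The deformation preserves this set, which proves the corollary.
\end{proof}

\section{Dimension three}\label{sectionThree}

The main goal of this section is to approximate all homeomorphisms of a cube by diffeomorphisms in a continuous way.
There are four stages: selecting, wrapping, straightening, and smoothing.
We then pass to other manifolds by fragmenting.

Fix a contractible metrizable space $Z$.
The letter $V$ denotes a compact smooth 3-dimensional submanifold of $\R^3$.
A \df{family in $V$} is a continuous map $z\mapsto f_z$ from $Z$ to $\hom(V)$ such that all the $f_z$ are the identity on one common neighborhood of $\partial V$.
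We extend these maps by the identity outside $V$.
The family is \df{smooth} when the $f_z$ are diffeomorphisms that depend continuously on $z$ in the $C^\infty$ topology.

For $k\in\{0,1,2\}$, let $F=\disk^k\times S$, where $S$ is respectively a closed orientable surface of genus 2, a circle, or a point.
Thus $F$ is a closed surface, an annulus, or a disk.
The last coordinate on $F\times\R$ is the \df{height}.
A smooth embedding is \df{rel boundary} when it sends interior to interior and agrees with the given inclusion to infinite order along the boundary of the ambient manifold.
We use four known results.

\begin{enumerate}[label=(T\arabic*)]
\item\label{Tmoise}
(Moise, Bing, Munkres \cite{moise,bing,munkres}; see also \cite{hamilton}.)
A homeomorphism of $V$ that is a smooth embedding near a closed set $A\supset\partial V$ is a uniform limit of diffeomorphisms that agree with it near $A$.
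\item\label{Tcerf}
(Cerf, Palais \cite{cerf,palais}.)
Let $A\subset V$ be a properly embedded compact surface, or a compact 3-dimensional submanifold containing a collar of $\partial V$.
Restriction from diffeomorphisms of $V$ to embeddings of $A$, both rel boundary, is a locally trivial fibration over a union of components.
Since $Z$ is contractible, a continuous map from $Z$ to these embeddings lifts as soon as one of its values does.
\item\label{Twald}
(Waldhausen \cite[Corollary 5.5]{waldhausen}, with Baer's theorem that homotopic diffeomorphisms of $F$ are isotopic.)
Let $J$ be an open interval.
An embedding $F\to F\times J$ rel boundary that is homotopic to a level, keeping $\partial F$ fixed, is isotopic to that level rel boundary.
\item\label{Thatcher}
(Hatcher, Ivanov \cite{hatcherHaken,ivanov}, as stated in \cite[Theorem 1(b)]{hatcherSpaces}.)
Let $K$ be a compact connected orientable irreducible 3-manifold with $\partial K\neq\emptyset$, and let $F\subset K$ be properly embedded and $\pi_1$-injective.
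In the space of embeddings $F\to K$ rel boundary, the component of the inclusion is weakly contractible.
\end{enumerate}

The exceptions in \cite{hatcherSpaces} are tori and closed fibers of surface bundles, and neither occurs in \ref{Thatcher}.
That reference prescribes an embedding only on $\partial F$.
By uniqueness of collars, prescribing it to infinite order does not change the weak homotopy type.

\subsection{Selecting}

In the first stage, we find diffeomorphisms that follow a given family in the height coordinate.

\begin{lemma}\label{lemmaSelect}
Let $F\times\R$ be smoothly embedded as an open subset of $V$ that meets $\partial V$ exactly in $\partial F\times\R$, and let $f_z$ be a family in $V$.
Then there is a smooth family $g_z$ in $V$ such that each of $g_z^{-1}f_z$ and $f_z^{-1}g_z$
\begin{enumerate}
\item
maps $F\times[-9,9]$ into $F\times\R$ and changes heights there by less than $1$, and
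\item
is homotopic to the inclusion as a map $F\times[-9,9]\to F\times\R$, keeping $\partial F\times[-9,9]$ fixed.
\end{enumerate}
\end{lemma}

\begin{proof}
Delete from $V$ a thin collar of $\partial V$ near which all the $f_z$ are the identity, chosen to meet $F\times[-11,11]$ in a product.
Keep the names $V$ and $F$ for what remains.
It now suffices to construct diffeomorphisms rel boundary, since these extend by the identity over the collar.

\emph{The cover.}
Let $T=\frac14\Z\cap[-10,10]$.
For $t\in T$, let $I_t$ and $J_t$ be the open intervals with center $t$ and radii $\frac18$ and $\frac1{16}$.
Choose $\delta>0$ so small that the following holds for all $t\in T$ and all $v\in\hom(V)$ that fix $\partial V$ pointwise and have $\|v\|<2\delta$.
The map $v$ sends $F\times J_t$ into $F\times I_t$, and it sends $F\times\{t\}$ into $F\times J_t$ by a map that is homotopic there to the inclusion, keeping the boundary fixed.
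By \ref{Tmoise} and paracompactness, there are a locally finite open cover $\{U_i\}$ of $Z$ and diffeomorphisms $d_i$ of $V$, each the identity near $\partial V$, such that
\[ \|f_z^{-1}d_i\|<\delta\qquad\text{for all } z\in U_i. \]
Then $\|d_i^{-1}d_j\|<2\delta$ whenever $U_i$ meets $U_j$.
For a simplex $\sigma$ of the nerve of the cover, put $U_\sigma=\bigcap_{i\in\sigma}U_i$.

\emph{The hulls.}
Fix $t\in T$.
Call an open subset of $\R^3$ \df{full} when it contains the ball bounded by each smooth 2-sphere that it contains.
Every open set has a smallest full open superset, its \df{hull}.
To obtain it, add all such balls, repeat, and take the union of the resulting sequence.
The hull of a connected set is connected.

The set $f_z(\inte F\times I_t)$ is full.
Indeed, it is aspherical, so a sphere in it is null-homotopic there and has winding number 0 about every point outside it.
Define
\[ W_\sigma=(\partial F\times J_t)\ \cup\ \operatorname{hull}\Big(\bigcup_{i\in\sigma}d_i(\inte F\times J_t)\Big). \]
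Each set $d_i(\inte F\times J_t)$ in this union lies in the full set $f_z(\inte F\times I_t)$ whenever $z\in U_\sigma$.
Therefore $W_\sigma$ is a connected open subset of $V$, and
\begin{equation}\label{equationHull}
W_\tau\subset W_\sigma\subset f_z(F\times I_t)\qquad\text{for all }\tau\subset\sigma\text{ and }z\in U_\sigma.
\end{equation}
Notice that no control is lost as the dimension of $\sigma$ grows.

\emph{The carriers.}
Let $e_i$ be the restriction of $d_i$ to $F\times\{t\}$.
For $i,j\in\sigma$, apply \ref{Twald} to $d_i^{-1}e_j$.
It shows that $e_j$ is isotopic to $e_i$ rel boundary within $d_i(F\times J_t)\subset W_\sigma$.
So all the $e_i$ with $i\in\sigma$ lie in one path component $E_\sigma$ of the space of embeddings $F\times\{t\}\to W_\sigma$ rel boundary, and $E_\tau\subset E_\sigma$ for $\tau\subset\sigma$.
For $e\in E_\sigma$ and $z\in U_\sigma$, the map $f_z^{-1}e$ is homotopic to the inclusion within $F\times I_t$, keeping the boundary fixed, since this is so for $e=e_i$.
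In particular, $e$ is $\pi_1$-injective in $W_\sigma$.

We claim that $E_\sigma$ is weakly contractible.
The surfaces in a compact family lie in the interior, relative to $V$, of a compact connected submanifold $K\subset W_\sigma$.
Add to $K$ those of the finitely many components of $\R^3\setminus K$ that lie in $W_\sigma$, and round the corners.
A smooth sphere in $\inte K$ bounds a ball in $W_\sigma$.
Any component of $\R^3\setminus K$ meeting this ball would lie inside it, and so would have been added.
Hence $K$ is irreducible, and the claim follows from \ref{Thatcher}.

\emph{The selection.}
By induction over skeleta, we can now map the nerve to the space of embeddings so that each vertex $i$ goes to $e_i$ and each simplex $\sigma$ goes into $E_\sigma$.
Compose this with the map from $Z$ to the nerve given by a partition of unity subordinate to the cover.
We obtain embeddings $e_z$, continuous in $z$ in the $C^\infty$ topology, with $e_z\in E_\sigma$ for $\sigma=\{i:z\in U_i\}$.
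By \eqref{equationHull}, the image of $e_z$ lies in $f_z(F\times I_t)$.

Do this for every $t\in T$, using the same cover.
The sets $f_z(F\times I_t)$ are disjoint, so we obtain embeddings $e_z$ of $F\times T$.
For $z\in U_i$, the embedding $e_z$ is isotopic to the restriction of $d_i$, with each level moving in its own set $f_z(F\times I_t)$.
By \ref{Tcerf}, the $e_z$ extend to diffeomorphisms $g_z$ rel boundary that depend continuously on $z$.

\emph{The heights.}
Put $v=f_z^{-1}g_z$, and let $Y=F\times[t,t']$ for $t<t'$ in $T$.
The surfaces $\partial Y$ and $v(\partial Y)$ are homotopic by a homotopy that is stationary on $\partial F\times[t,t']$ and otherwise stays in $F\times(I_t\cup I_{t'})$.
A point is interior to a compact region in $\R^3$ exactly when the boundary of the region winds around it an odd number of times.
So $Y$ and $v(Y)$ coincide outside $F\times(I_t\cup I_{t'})$.
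Taking consecutive levels shows that $v$ maps $F\times[-10,10]$ into $F\times\R$ and changes heights by less than $\frac12$.
Taking the extreme levels shows that the image contains $F\times[-9,9]$.
This proves part 1 for $v$ and $v^{-1}$.
Part 2 holds for $v$, even on $F\times[-10,10]$, because it holds on $F\times\{0\}$ and the product deformation retracts to the union of that level and its side wall.
Composing the homotopy with $v^{-1}$ gives part 2 for $v^{-1}$.
\end{proof}

\subsection{Wrapping}

In the second stage, we make the difference between the two families periodic.
This is Edwards' construction \cite{edwardskirby}, which needs control only in the height.
Let $\tau$ be the translation of $F\times\R$ that adds $10$ to the height.

\begin{lemma}\label{lemmaWrap}
Let $u_z=g_z^{-1}f_z$ be as in Lemma \ref{lemmaSelect}.
There are homeomorphisms $w_z$ of $F\times\R$, continuous in $z$, that commute with $\tau$ and agree with $u_z$ on $F\times[-1,1]$.
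They are the identity on a common product neighborhood of $\partial F\times\R$, and each is homotopic to the identity keeping $\partial F\times\R$ fixed.
\end{lemma}

\begin{proof}
We omit $z$ from the notation.
Fix increasing homeomorphisms $\alpha$ and $\beta$ of $\R$, acting on $F\times\R$ through the height, as follows.
The map $\beta$ is supported in $[-8,8]$ and equals $\tau$ on $[-7,-3]$.
The map $\alpha$ is the identity on $[3,\infty)$ and sends $-9$ to $2$.
The conjugate $u\beta u^{-1}$ is supported in $F\times[-9,9]$, so
\[ \gamma=\alpha\,\beta\,(u\beta u^{-1})^{-1}\alpha^{-1} \]
is supported in $F\times[2,9]$.
It is continuous in $z$, and it is the identity near $\partial F\times\R$, where $u\beta u^{-1}=\beta$.

On $F\times[-6,1]$ we have $\gamma u=u$, since there the height of $u$ is less than 2.
For $t\in[4,6]$, the point $u(x,t)$ has height in $(3,7)$ and the point $u(x,t-10)$ has height in $(-7,-3)$, so
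\[ \gamma u(x,t)=\alpha\beta u\beta^{-1}(x,t)=\alpha\beta u(x,t-10)=\tau u(x,t-10)=\tau\gamma u(x,t-10). \]
Hence the restriction of $\gamma u$ to $F\times[-6,6]$ extends to a map $w$ that commutes with $\tau$.
This map is a proper local homeomorphism of $F\times\R$, so it is a covering map.
It equals $u$ on $F\times\{0\}$, so it is homotopic to the identity keeping $\partial F\times\R$ fixed.
In particular the covering has one sheet.
\end{proof}

\subsection{Straightening}

In the third stage, we make the family smooth near the core of a handle, by a change that is supported in the handle.

\begin{lemma}\label{lemmaHandle}
Let $k\leq2$, and let $\Omega=\disk^k\times\R^{3-k}$ be smoothly embedded as an open subset of $V$ that meets $\partial V$ exactly in $\partial\Omega$.
Let $c=\disk^k\times\{0\}$, and let $f_z$ be a family in $V$.
Then there are a family $\psi_z$ in $V$, supported in a common compact subset of $\Omega$, and a smooth family $g_z$ in $V$, such that $g_z^{-1}f_z\psi_z$ is the identity on a common neighborhood of $\partial V\cup c$.
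\end{lemma}

\begin{proof}
Fix a universal covering $\R^{2-k}\to S$.
For $k=0$, take the exponential map of a hyperbolic metric on $S$.
Taking the product with $\disk^k$ and $\R$ gives a universal covering $\pi:\Omega\to F\times\R$.
Since $\exp^{-1}$ is 1-Lipschitz on the hyperbolic plane, Euclidean distances in $\Omega$ are at most the distances in the lifted product metric.
An open smooth embedding of $S\times\R$ in $\R^{3-k}$ gives an embedding $\iota:F\times\R\to\Omega$ that preserves the $\disk^k$ coordinate.
After composing with a diffeomorphism of $\R^{3-k}$, we may assume that $\iota\pi$ is the identity on $P=\disk^k\times\eps\disk^{3-k}$ for some $\eps\in(0,1)$.

Apply Lemmas \ref{lemmaSelect} and \ref{lemmaWrap} to the embedding $\iota$.
This gives $f_z=g^0_zu_z$, with $g_z^0$ a smooth family, and periodic homeomorphisms $w_z$.
Lifting a homotopy from the identity to $w_z$ gives a lift $\widetilde w_z$ to $\Omega$ that commutes with the deck transformations and fixes $\partial\Omega$ pointwise.
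There is only one such lift, because either $\partial\Omega\neq\emptyset$ or $\pi_1(S)$ has trivial center.
So $\widetilde w_z$ is continuous in $z$ and commutes with $\tau$.
Since $\tau$ and the deck transformations generate a cocompact group, $\widetilde w_z$ moves points a bounded distance, and the bound is locally uniform in $z$.
There is $\lambda<1$ such that every $\widetilde w_z$ is supported in $\lambda\disk^k\times\R^{3-k}$.
Since $\pi(P)\subset F\times[-1,1]$, we have $\iota\pi\widetilde w_z=\iota w_z\pi=u_z$ on $P$.

Extend $\widetilde w_z$ by the identity to $\R^k\times\R^{3-k}$.
Let $j$ be a radial diffeomorphism from this space onto its open ball of radius 3 that is the identity on the ball of radius 2 and does not increase norms.
The image under $j$ of a set of bounded diameter becomes small as the set tends to infinity.
So $\theta_z=j\widetilde w_zj^{-1}$ extends by the identity to a homeomorphism, which is continuous in $z$ and supported in $\lambda\disk^k\times3\disk^{3-k}$.
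Thus $\theta_z$ is a family in the manifold $V'\subset\Omega$ obtained by rounding the corners of $\disk^k\times4\disk^{3-k}$.
Since $j$ is the identity on $P$,
\begin{equation}\label{equationFactor}
f_z=g_z^0\,\iota\pi j^{-1}\,\theta_z\qquad\text{on }P.
\end{equation}

This shows that $f_z\theta_z^{-1}$ is smooth on $\theta_z(P)$, but that set need not contain $c$.
We correct this by selecting a second time.
Compose $\iota$ with a smooth compression of $\R^{3-k}$ into $\eps\disk^{3-k}$ that fixes 0.
We obtain a new copy of $F\times\R$, which lies in $P$ and has $c\subset F\times\{0\}$.
Let $A$ be the part $F\times[-1,1]$ of this copy, which is a neighborhood of $c$ in $V$.
Lemma \ref{lemmaSelect}, applied to the family $\theta_z$ in $V'$, gives a smooth family $h_z$ in $V'$ such that $\psi_z=\theta_z^{-1}h_z$ maps $A$ into $P$.
By \eqref{equationFactor},
\[ f_z\psi_z=g_z^0\,\iota\pi j^{-1}\,h_z\qquad\text{on }A. \]
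The right side is an immersion that depends continuously on $z$ in the $C^\infty$ topology, and the left side is injective.
Also, $f_z\psi_z$ is the identity on a common collar of $\partial V$.
So we may choose a compact smooth neighborhood $A'$ of $\partial V\cup c$ near which the $f_z\psi_z$ are smooth embeddings, continuous in $z$ in the $C^\infty$ topology.
By \ref{Tmoise}, one of their restrictions to $A'$ extends to a diffeomorphism of $V$.
By \ref{Tcerf}, all of them extend to a smooth family $g_z$.
\end{proof}

\subsection{Smoothing}

In the fourth stage, we straighten along the cells of a fine grid.
Let $\HH$ be the group of homeomorphisms of $\R^3$ supported in the cube $[-1,1]^3$.
Let $\DD$ be the subgroup of diffeomorphisms, with the $C^\infty$ topology.
It is an open subset of a Fr\'echet space, so it is an ANR.
For $f\in\HH$, let $f^{\langle s\rangle}(x)=sf(x/s)$ for $0<s\leq1$, and let $f^{\langle0\rangle}=\id$.
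This is Alexander's contraction of $\HH$, and $\|f^{\langle s\rangle}\|=s\|f\|$.

\begin{lemma}\label{lemmaSmooth}
For each integer $n\geq2$ there is a continuous map $G_n:\HH\to\DD$ such that
\[ \big\|(f^{\langle1-1/n\rangle})^{-1}G_n(f)\big\|<14/n\qquad\text{for all }f\in\HH. \]
\end{lemma}

\begin{lemma}\label{lemmaAR}
The group $\HH$ is an AR.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemmaSmooth}]
Take $Z=\HH$ and $f^0_z=z^{\langle1-1/n\rangle}$.
Divide the cube into cubes of side $1/n$.
List the cells of dimension at most 2 that do not lie in its boundary as $e_1,\dots,e_m$, in order of increasing dimension.
Let $C_i$ be the union of $e_1,\dots,e_i$ and the complement of the open cube.
We construct homeomorphisms $f^i_z$, continuous in $z$, that are the identity on a common neighborhood of $C_i$.

Suppose that the maps $f_z^{i-1}$ are supported in a compact set $Y$ disjoint from $C_{i-1}$, and let $k=\dim e_i$.
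Since $\partial e_i\subset C_{i-1}$, there is a smooth closed $k$-disk $c$ in the interior of $e_i$ whose interior contains $e_i\cap Y$.
Choose $V$ disjoint from $C_{i-1}$, with $Y\subset\inte V$, so that near $e_i$ it is the product of $c$ with a small normal disk.
Let $\Omega_i$ be a tubular neighborhood of $c$ in $V$, so thin that its points are within $1/n$ of $e_i$ and are closer to $e_i$ than to any other $k$-cell.
Lemma \ref{lemmaHandle} gives families $\psi_z^i$ and $g_z^i$, and we put
\[ f_z^i=(g_z^i)^{-1}f_z^{i-1}\psi_z^i. \]

Finally, let $G_n(z)=g_z^1\cdots g_z^m$.
Then
\[ (f_z^0)^{-1}G_n(z)=\psi_z^1\cdots\psi_z^m\,(f_z^m)^{-1}. \]
The sets $\Omega_i$ for cells of one dimension are disjoint and have diameter less than $4/n$.
So the product of the $\psi_z^i$ moves points by less than $12/n$.
The map $f^m_z$ is the identity near the 2-skeleton, so it preserves each small cube and moves points by less than $2/n$.
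\end{proof}

\begin{proof}[Proof of Lemma \ref{lemmaAR}]
We use Hanner's criterion \cite[Theorem 7.2]{hanner}.
Let $X$ be a separable metric space with homotopies $\Theta_n$ from $\id_X$ to maps that factor through ANRs.
If $\Theta_n(x_n,t_n)\to x$ whenever $x_n\to x$ and $t_n\in[0,1]$, then $X$ is an ANR.

For $X=\HH$, let $\Theta_n$ first move $f$ through the maps $f^{\langle s\rangle}$ to $f'=f^{\langle1-1/n\rangle}$.
Then let it move $f'$ to $G_n(f)$ through the maps $f'\circ\big((f')^{-1}G_n(f)\big)^{\langle s\rangle}$ for $s\in[0,1]$.
The final map factors through $\DD$, and the convergence condition follows from Lemma \ref{lemmaSmooth} and uniform continuity.
So $\HH$ is a contractible ANR, and therefore an AR.
\end{proof}

\subsection{Fragmenting}

It is well known that the homeomorphism group problem reduces to the case of the ball.
We need this reduction with a finite symmetry group.

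\begin{lemma}\label{lemmaFragment}
Let $M$ be a compact Riemannian 3-manifold, and let $\Gamma$ be a finite group of isometries that acts freely.
Then $\B_r$ is a $\Gamma$-ANR for some $r>0$.
\end{lemma}

\begin{proof}
Let $C$ be a compact subset of an open set $U\subset M$, and let $D'$ be a neighborhood of a closed set $D$.
By \cite[Theorem 5.1]{edwardskirby}, there is a continuous map $\chi$ from a neighborhood of $\id$ in $\hom(M)$ to the homeomorphisms supported in $U$ with the following properties.
We have $\chi(\id)=\id$, the map $\chi(f)$ agrees with $f$ on $C$, and $\chi(f)$ is the identity on $D$ whenever $f$ is the identity on $D'$.
If the $\Gamma$-translates of $U$ are disjoint and $D$ and $D'$ are invariant, put
\[ \chi^\Gamma(f)=\prod_{\gamma\in\Gamma}\gamma\,\chi(\gamma^{-1}f\gamma)\,\gamma^{-1}. \]
The factors have disjoint supports, so $\chi^\Gamma$ is equivariant.
If $f$ is the identity on $D'$, then $\chi^\Gamma(f)^{-1}f$ is the identity on $D\cup\Gamma C$.

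Choose coordinate balls or half-balls $B_1,\dots,B_m$, each disjoint from its other translates, such that the translates of their interiors in $M$ cover $M$.
Apply the construction in each $B_i$ in turn, slightly shrinking at each step the sets on which we have already reached the identity.
For small $r$, this writes each $f\in\B_r$ as $f_1\cdots f_m$, where $f_i$ depends continuously and equivariantly on $f$ and belongs to the group $X_i$ of homeomorphisms supported in $\Gamma B_i$.
So the multiplication map $\mu:\prod_iX_i\to\hom(M)$ has an equivariant section over $\B_r$, and $\B_r$ is an equivariant retract of the open set $\mu^{-1}(\B_r)$.

It remains to see that $X_i$ is a $\Gamma$-AR.
An equivariant map to $X_i$ is the same as an ordinary map to the group of homeomorphisms supported in $B_i$, so we need that group to be an AR.
For a ball it is $\HH$.
For a half-ball, restriction to $B_i\cap\partial M$ has a section given by coning.
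So the group is homeomorphic to the product of $\HH$ with the group of homeomorphisms of $\disk^2$ that fix the boundary, which is an AR by \cite{mason}.
\end{proof}

\subsection{Putting it together}

\begin{proof}[Proof of Theorem \ref{theoremANR}]
The statement about the ball is Lemma \ref{lemmaAR}.
Every compact 3-manifold $M$ is smoothable, so Lemma \ref{lemmaFragment} with trivial $\Gamma$ shows that $\hom(M)$ is covered by open ANRs.
Hence it is an ANR.
A separable, completely metrizable ANR group that is not locally compact is an $\ell_2$-manifold \cite{dobrowolski}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollaryThree}]
The inclusion of $\isom(M)$ in the diffeomorphism group is a homotopy equivalence.
In curvature $1$ this is the generalized Smale conjecture, completed in \cite{bamlerkleiner}, and in curvature $-1$ it is \cite{gabai}.
The inclusion of the diffeomorphism group in $\hom(M)$ is a weak homotopy equivalence \cite{cerf,hatcherSmale}.
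Apply Lemmas \ref{lemmaFragment} and \ref{lemmaReduction} with trivial $\Gamma$, in which case only the trivial subgroup has fixed points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theoremThree}]
By Lemmas \ref{lemmaFragment} and \ref{lemmaReduction}, it remains to compare the fixed sets of a group $L$ of the form \eqref{equationGraph}.
The groups $H$ and $H'=fHf^{-1}$ both act freely.
The spherical manifolds $\sphere^3/H$ and $\sphere^3/H'$ are homeomorphic, hence diffeomorphic \cite{moise,munkres}, hence isometric \cite{derham}.
By Corollary \ref{corollaryThree}, the isometries between them include into the homeomorphisms between them by a homotopy equivalence.
The space $\N(H,H')$ is a covering space of the latter, and the preimage of the isometries is $\N(H,H')\cap\orth_4$.
So the inclusion of $\N(H,H')\cap\orth_4$ in $\N(H,H')$ is a weak homotopy equivalence.
Restricting to the open and closed subset $\hom(\sphere^3)^L$ completes the proof.
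\end{proof}

\end{document}
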